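\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\BB}{{\mathcal B}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^{d-1}}
\newcommand{\dist}{{\operatorname{dist}}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{remarko}[teo]{Remark}
\allowdisplaybreaks[1]

\title[Singular integrals on linear images of a measure]
{Singular integrals on linear images of a measure:\\ rectifiability in generic position}
\author{Claude}
\date{Autonomous unpublished manuscript}

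\begin{document}

\begin{abstract}
Let $0<s<d$ and let $E\subset\R^d$ have finite $s$-dimensional Hausdorff measure, with $E$ purely unrectifiable if $s$ is an integer. It is conjectured that the maximal $s$-dimensional Riesz transform is infinite almost everywhere on $E$. We prove this, for all $s$ and $d$, after $E$ is stretched by any fixed factor different from $1$ in almost any direction. In the same generic sense, we prove the conjectured description of the measures with $L^2$ bounded Riesz transform by the Wolff and Jones energies. If one allows almost every linear map, then both results hold for every nonzero odd homogeneous real analytic kernel, even a scalar one. No lower density assumption is made.
\end{abstract}
\maketitle

\section{Introduction}

One reason to study the $\rho$-variation of singular integrals on Lipschitz graphs and uniformly rectifiable sets (see \cite{MT1}, \cite{Mas}, \cite{MT2}, and \cite{MT3}) was the question of David and Semmes of whether the Riesz transform detects rectifiability. The variation controls the difference of two truncations at comparable scales, and Mas and Tolsa \cite{MT2} turned this into geometry. The $L^2$ boundedness of the operator gives no such control directly, because different scales may cancel. In this paper we show that the missing information can be recovered by deforming the kernel linearly.

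Throughout the paper $d\geq2$ is an integer and $0<s<d$ is real. Let $\KK$ be the Banach space of odd $C^2$ functions $L:\R^d\setminus\{0\}\to\C$ with
$$\|L\|_\KK:=\max_{0\leq j\leq2}\,\sup_{x\neq0}|x|^{s+j}|\nabla^jL(x)|<\infty.$$
For integer $s$ this is the class of kernels considered in \cite{Mas}. By {\em homogeneous} we mean homogeneous of degree $-s$. Given a measure $\nu$, set
$$T_{L,\epsilon}\nu(x):=\int_{|x-y|>\epsilon}L(x-y)\,d\nu(y),\qquad T_{L,*}\nu(x):=\sup_{\epsilon>0}|T_{L,\epsilon}\nu(x)|.$$
For a positive Radon measure $\mu$, let $\|T_L\|_\mu$ be the supremum over $\epsilon>0$ of the norm of $f\mapsto T_{L,\epsilon}(f\mu)$ in $L^2(\mu)$. We say that $T_L$ is bounded in $L^2(\mu)$ if $\|T_L\|_\mu<\infty$. We use the same notation for vector valued kernels. The Riesz transform $R$ corresponds to the kernel $x/|x|^{s+1}$. We also set
$$\NN(\mu):=\sup_{\|L\|_\KK\leq1}\|T_L\|_\mu,\qquad \theta_\mu(x,r):=\frac{\mu(B(x,r))}{r^s},\qquad\Theta(\mu):=\sup_{x,r}\theta_\mu(x,r).$$
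Given $\psi\in C_c^\infty(\R^d)$, we write $\psi_r:=r^{-s}\psi(\cdot/r)$ and
$$S_\psi\nu(x):=\bigg(\int_0^\infty|\psi_r*\nu(x)|^2\,\frac{dr}r\bigg)^{1/2}.$$

\begin{defi}[Energy condition]
If $s\in\N$, set
$$\beta_\mu(x,r)^2:=\inf_P\frac1{r^s}\int_{B(x,r)}\frac{\dist(y,P)^2}{r^2}\,d\mu(y),$$
where $P$ runs over the affine $s$-planes, and $e_\mu:=\beta_\mu^2\,\theta_\mu$. If $s\notin\N$, set $e_\mu:=\theta_\mu^2$. We say that $\mu$ satisfies the {\em energy condition} if $\Theta(\mu)<\infty$ and, for some $C>0$ and all cubes $Q$,
$$\int_Q\int_0^\infty e_{\mu|_Q}(x,r)\,\frac{dr}r\,d\mu(x)\leq C\mu(Q).$$
\end{defi}

The following theorem is due to Jaye, Nazarov, and Tolsa \cite{JNT}. For the implication $(a)\Rightarrow(b)$ with $C^2$ kernels see \cite{G} if $s\in\N$, and \cite{ENV1}, \cite{JNRT} otherwise. The uniformity over $\KK$ follows from the Banach-Steinhaus theorem.

\begin{teo}\label{t:JNT}
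For a Radon measure $\mu$ without atoms, the following are equivalent:
\begin{itemize}
\item[$(a)$] $\mu$ satisfies the energy condition,
\item[$(b)$] $\NN(\mu)<\infty$,
\item[$(c)$] $f\mapsto S_\psi(f\mu)$ is bounded in $L^2(\mu)$ for every odd $\psi\in C^\infty_c(\R^d)$.
\end{itemize}
\end{teo}

We denote by $\HH^s_E$ the Hausdorff measure $\HH^s$ restricted to $E$. We call a Borel set $E\subset\R^d$ {\em irregular} if $\HH^s(E)<\infty$ and either $s\notin\N$, or $s\in\N$ and $E$ is purely $s$-unrectifiable. Two central conjectures in the area assert that the Riesz transform alone is as informative as the whole class $\KK$.

\begin{itemize}
\item[(I)] If $\mu$ has no atoms and $R$ is bounded in $L^2(\mu)$, then $\mu$ satisfies the energy condition.
\item[(II)] If $E$ is irregular, then $R_*\HH^s_E=\infty$ at $\HH^s$ almost every point of $E$.
\end{itemize}

For $s\in\N$, (II) is the qualitative David-Semmes problem, also known as David's conjecture (see \cite{T3}). It was proved for $s<1$ in \cite{P}, for $s=1$ in \cite{D2} and \cite{Le}, for $s=d-1$ in \cite{NToV2}, and for $s>d-1$ in \cite{ENV2}. Statement (I) was proved for $s<1$ in \cite{MPV}, for $s=1$ in the plane in \cite{AT}, for $s=d-1$ in \cite{DT}, and for $s>d-1$ in \cite{JNRT}. These proofs use either the positivity of Melnikov's symmetrization \cite{Me} or a maximum principle, and neither tool is available for $1<s<d-1$. For AD regular measures the David-Semmes problem was solved in \cite{MMV} for $s=1$ and in \cite{NToV1} for $s=d-1$, and a solution for the remaining integers has been announced in \cite{O}.

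Our first main result shows that, for all $s$ and $d$, both (I) and (II) hold after an arbitrarily slight stretch in a generic direction. Fix $\tau>0$ with $\tau\neq1$. For $e\in\Sp$, set
$$A_ex:=x+(\tau-1)(x\cdot e)e,\qquad K_e(x):=\frac{x}{|A_ex|^{s+1}}.$$
Up to a constant matrix and the shape of the truncations, $T_{K_e}$ on $\mu$ is the Riesz transform on the image of $\mu$ by $A_e$. A subset of a connected real analytic manifold is called {\em thin} if it is contained in the zero set of a real analytic function that does not vanish identically. Thin sets are nowhere dense and have measure zero.

\begin{teo}\label{t:riesz}
Let $0<s<d$ and $\tau\in(0,\infty)\setminus\{1\}$, and let $\mu$ be any Radon measure without atoms.
\begin{itemize}
\item[$(a)$] There exist $e_1,\ldots,e_M\in\Sp$ and $C>0$, depending only on $d$, $s$, and $\tau$, such that $\NN(\mu)\leq C\max_i\|T_{K_{e_i}}\|_\mu$.
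\item[$(b)$] If $\mu$ does not satisfy the energy condition, then the set of $e\in\Sp$ such that $T_{K_e}$ is bounded in $L^2(\mu)$ is thin.
\item[$(c)$] If $0<\NN(\mu)<\infty$ and $\delta>0$, then the set of $e\in\Sp$ such that $\|T_{K_e}\|_\mu\leq\delta\NN(\mu)$ has measure at most $C\delta^c$, where $C,c>0$ depend only on $d$, $s$, and $\tau$.
\item[$(d)$] If $E$ is irregular then, for almost every $e\in\Sp$, we have $R_*\HH^s_{A_eE}=\infty$ at $\HH^s$ almost every point of $A_eE$.
\end{itemize}
\end{teo}

The second main result says that, in generic position, the choice of the kernel is irrelevant. We denote by $GL^+(d)$ the group of real $d\times d$ matrices with positive determinant.

\begin{teo}\label{t:general}
Let $0<s<d$ and let $K:\R^d\setminus\{0\}\to\R$ be odd, homogeneous, real analytic, and not identically zero.
\begin{itemize}
\item[$(a)$] Every set $G\subset GL^+(d)$ which is not thin contains matrices $A_1,\ldots,A_M$ such that $\NN(\mu)\leq C\max_i\|T_{K\circ A_i}\|_\mu$ for some $C>0$ and all Radon measures $\mu$ without atoms.
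\item[$(b)$] If $\mu$ has no atoms and does not satisfy the energy condition, then the set of $A\in GL^+(d)$ such that $T_{K\circ A}$ is bounded in $L^2(\mu)$ is thin.
\item[$(c)$] If $E$ is irregular then, for almost every $A\in GL^+(d)$, we have $T_{K,*}\HH^s_{AE}=\infty$ at $\HH^s$ almost every point of $AE$.
\end{itemize}
\end{teo}

\begin{remarko}
The exceptional sets in Theorem \ref{t:general} cannot be removed. Jaye and Nazarov \cite{JN} constructed a purely unrectifiable planar set of finite length carrying a measure for which the kernel $\bar z/z^2$ gives a bounded operator. Also, if $K(x)=x_1/|x|^2$ in the plane and $\mu$ is any measure on a line, then $T_{K\circ A}$ vanishes in $L^2(\mu)$ for a hypersurface of matrices $A$. For the Riesz kernel one expects no exceptions, but we do not prove this. In particular, we do not prove (I) and (II) themselves.
\end{remarko}

We obtain two direct consequences. The first one reduces (I) to an invariance property under a single linear map.

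\begin{coro}\label{c:inv}
Let $A(x_1,\ldots,x_d):=(2x_1,x_2,\ldots,x_d)$. For given $s$ and $d$, {\em (I)} holds if and only if the class of measures $\mu$ without atoms such that $R$ is bounded in $L^2(\mu)$ is closed under taking images by $A$.
\end{coro}

\begin{coro}\label{c:var}
Let $K$ be as in Theorem \ref{t:general} and let $\mu$ be an $s$-dimensional AD regular measure. Suppose that $T_{K\circ A}$ is bounded in $L^2(\mu)$ for a set of matrices $A\in GL^+(d)$ of positive measure. Then $s\in\N$ and $\mu$ is uniformly rectifiable. Hence, for all $L\in\KK$ and $\rho>2$, the $\rho$-variation of $\{T_{L,\epsilon}\}_{\epsilon>0}$ is bounded in $L^p(\mu)$ for $1<p<\infty$, and from the space of finite measures to $L^{1,\infty}(\mu)$.
\end{coro}

The main step of the proofs is an inequality showing that the odd homogeneous kernels control the kernels of complex order $-s-it$, and therefore the square functions. As in \cite{Me}, it comes from permuting three points. For $s>1$ the symmetrized Riesz kernel changes sign (see \cite{F}), so we use positive definiteness in place of pointwise positivity. A compactness argument based on Theorem \ref{t:JNT} then shows that any family of homogeneous kernels with dense span has a finite subfamily which controls $\NN(\mu)$.

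The paper is organized as follows. Section \ref{s:prelim} collects some known results and two elementary lemmas. The inequality just mentioned is proved in Section \ref{s:main}, and the compactness argument is given in Section \ref{s:finite}. In Section \ref{s:span} we check that our two families of kernels have dense span, and in Section \ref{s:end} we prove the theorems and the corollaries.

We write $X\lesssim Y$ if $X\leq CY$, where $C$ may depend on $d$, $s$, and other parameters that have been fixed, and $X\approx Y$ if $X\lesssim Y\lesssim X$. A positive measure is called {\em regular} if it has compact support and a bounded density with respect to the Lebesgue measure. For a regular $\nu$, the integral $T_L\nu:=L*\nu$ converges absolutely, and $\NN(\nu)<\infty$ by Schur's test.

\section{Preliminaries}\label{s:prelim}

\subsection{Results from non-homogeneous Calder\'on-Zygmund theory}
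Besides Theorem \ref{t:JNT}, we use the following known facts.

\begin{teo}\label{t:known}
Let $\mu$ be a Radon measure and $L\in\KK$.
\begin{itemize}
\item[$(a)$] Suppose that $\Theta(\mu)<\infty$, $\psi\in C_c^\infty(\R^d)$, and $\int_Q\int_0^{\ell(Q)}|\psi_r*\mu|^2\frac{dr}r\,d\mu\leq C\mu(3Q)$ for every cube $Q$, where $\ell(Q)$ is the side length. Then $f\mapsto S_\psi(f\mu)$ is bounded in $L^2(\mu)$.
\item[$(b)$] If $\mu$ is finite and $T_{L,*}\mu+\sup_r\theta_\mu(\cdot,r)<\infty$ on a set $F_0$ with $\mu(F_0)>0$, then there exists $F\subset F_0$ with $\mu(F)>0$, $\Theta(\mu|_F)<\infty$, and $\|T_L\|_{\mu|_F}<\infty$.
\item[$(c)$] If $\Theta(\mu)+\|T_L\|_\mu<\infty$, then $T_{L,*}\nu<\infty$ $\mu$-a.e.\ for every finite measure $\nu$.
\item[$(d)$] Let $s\in\N$ and $\mu=\HH^s_F$ with $\HH^s(F)<\infty$. Suppose that $R$ is bounded in $L^2(\mu)$ and that $\lim_{r\to0}\psi_r*\mu=0$ $\mu$-a.e.\ for every odd Lipschitz function $\psi$ with compact support. Then $F$ is $s$-rectifiable.
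\end{itemize}
\end{teo}

Part $(a)$ is the $T1$ theorem for square functions \cite{MM}. Part $(b)$ is the theorem of Nazarov, Treil, and Volberg on suppressed kernels (see \cite{NTrV}, \cite{V}, and \cite{FV}). Part $(c)$ follows from the weak type estimate for measures in \cite[Chapter 2]{T2}. In $(d)$, the hypotheses imply that the principal values of $R\mu$ exist $\mu$-a.e., by the results of Jaye and Merch\'an \cite{JM1}, \cite{JM2}. Then $F$ is rectifiable by Tolsa's theorem \cite{T1}.

\subsection{Growth and regularization}
The first lemma is a variant of \cite[Proposition III.1.4]{D1}.

\begin{lema}\label{l:growth}
Let $L_1,\ldots,L_M\in\KK$ be real and homogeneous, with no common zero. Then $\Theta(\mu)\lesssim\max_i\|T_{L_i}\|_\mu$ for all Radon measures $\mu$ without atoms.
\end{lema}

\begin{proof}
By homogeneity in $\mu$, it suffices to show that $\Theta(\mu)\lesssim1$ when all the norms are at most $1$. By compactness, there is $c>0$ such that for every $p\neq0$ one of the functions $\pm L_i$ is at least $c|p|^{-s}$ on $B(p,c|p|)$. Set $D:=\sqrt d/c$ and fix an integer $N\geq4D+6$.

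Divide a closed cube $Q$ of side $\ell$, with $\mu(Q)>0$, into $N^d$ equal cubes, and let $P$ be one with the largest measure. If $P'$ is another one and $\dist(P,P')\geq D\ell/N$, then some $\pm L_i$ is $\gtrsim\ell^{-s}$ on $P-P'$. Testing on the characteristic functions of $P$ and $P'$ gives $\mu(P)\mu(P')\lesssim\ell^{2s}$. The remaining cubes lie in a closed cube $Q_1\subset Q$ of side $\ell/2$. Therefore
$$\mu(Q_1)\geq\mu(Q)-C\ell^{2s}/\mu(Q).$$
If $\mu(Q)/\ell^s$ exceeded a large constant, iteration would give nested closed cubes $Q_j$ of side $2^{-j}\ell$ with $\mu(Q_j)\geq\mu(Q)/2$, and $\mu$ would have an atom.
\end{proof}

We say that a finite family of real homogeneous kernels $L_1,\ldots,L_M\in\KK$ is {\em sufficient} if they have no common zero and, for some $C>0$,
\begin{equation}\label{e:suff}
\NN(\nu)\leq C\max_i\|T_{L_i}\|_\nu\quad\text{for all regular measures }\nu.
\end{equation}
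Since $\|T_L\|_\nu\leq\|T_{L'}\|_\nu+\|L-L'\|_\KK\,\NN(\nu)$ and $\NN(\nu)<\infty$, sufficiency is an open condition on $(L_1,\ldots,L_M)$.

\begin{lema}\label{l:reg}
For a sufficient family, $(\ref{e:suff})$ holds, with a larger constant, for all Radon measures without atoms.
\end{lema}

\begin{proof}
Let $\mu$ have no atoms and $\max_i\|T_{L_i}\|_\mu\leq1$. We must show that $\NN(\mu)\lesssim1$, and we may assume that $\mu$ has compact support. By Lemma \ref{l:growth}, $\Theta(\mu)\lesssim1$. Let $m_\epsilon$ be the normalized Lebesgue measure on $B(0,\epsilon)$. The measure $\mu_\epsilon:=\mu*m_\epsilon$ is regular, with density $\lesssim\epsilon^{s-d}$.

We claim that $\|T_{L_i}\|_{\mu_\epsilon}\lesssim1$. By Schur's test, the part of the kernel in $B(0,4\epsilon)$ contributes $O(1)$. So it is enough to consider $\widetilde L:=L_i\chi_{\{|\cdot|>\delta\}}$ with $\delta\geq4\epsilon$. The corresponding bilinear form on $L^2(\mu_\epsilon)$ is
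$$\iint\bigg(\iint\widetilde L(x-y+h-h')f(y+h')g(x+h)\,d\mu(y)\,d\mu(x)\bigg)dm_\epsilon(h)\,dm_\epsilon(h').$$
We have $|\widetilde L(p+h-h')-\widetilde L(p)|\lesssim\delta(\delta+|p|)^{-s-1}$, and this last kernel has norm $\lesssim\Theta(\mu)$ in $L^2(\mu)$ by Schur's test. Thus the inner integral is $\lesssim\|f(\cdot+h')\|_{L^2(\mu)}\|g(\cdot+h)\|_{L^2(\mu)}$, and the claim follows by Cauchy-Schwarz.

By (\ref{e:suff}), $\NN(\mu_\epsilon)\lesssim1$. Let $\|L\|_\KK\leq1$, and let $\varphi$ be a smooth radial function which vanishes on $B(0,1/2)$ and equals $1$ outside $B(0,1)$. The kernel $L^\delta:=L\varphi(\cdot/\delta)$ is continuous and $\|L^\delta\|_\KK\lesssim1$. Testing on continuous functions and letting $\epsilon\to0$, we see that $f\mapsto L^\delta*(f\mu)$ has norm $\lesssim1$ in $L^2(\mu)$. This operator differs from $f\mapsto T_{L,\delta}(f\mu)$ by one of norm $\lesssim\Theta(\mu)$.
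\end{proof}

\section{Homogeneous kernels control the kernels of complex order}\label{s:main}

For an integer $k\geq0$, $t\in\R$, and a regular measure $\nu$, consider the tensor valued function
$$R_{k,t}\nu(x):=\int\frac{(x-y)^{\otimes k}}{|x-y|^{s+k+it}}\,d\nu(y).$$
Tensors carry the inner product for which $\langle Y^{\otimes k},Z^{\otimes k}\rangle=(Y\cdot Z)^k$. In this section we prove the following estimate.

\begin{propo}\label{p:main}
Let $J\geq1$ be an integer, $k$ an odd positive integer, and $t_0>0$. There exists $C>0$ such that, for all regular measures $\nu$,
$$\int_{-t_0}^{t_0}\|R_{k,t}\nu\|_{L^2(\nu)}^2\,dt\leq C\sum_{j\text{ odd}}j^{s-J}\|R_{j,0}\nu\|_{L^2(\nu)}^2.$$
\end{propo}

\subsection{A positivity lemma}
For $a\in\R$ we always write $q:=1+a^2$.

\begin{lema}\label{l:pos}
For every integer $J\geq1$ there exists an odd continuous function $W:\R\to\R$ with $|W(a)|\lesssim q^{-J-1}$ such that the function
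$$m(a,t):=\int_0^\infty W(v-a)\cos\Big(t\log\frac v{\sqrt q}\Big)\,dv$$
satisfies, for all $a\geq0$ and $t\in\R$,
\begin{equation}\label{e:pos}
m(a,t)+m(-a,t)>0\quad\text{and}\quad m(a,t)-m(-a,t)\geq0.
\end{equation}
\end{lema}

\begin{proof}
The function $a/(1+a^2)^3$ satisfies (\ref{e:pos}), and we will correct it at infinity to improve its decay. We may assume that $t\geq0$.

{\em Step 1: an explicit family.} For $\lambda\geq1$, let $W_\lambda(b):=b/(\lambda+b^2)^2$, and let $m_\lambda$ be the corresponding function $m$. Set
$$\kappa:=\sqrt\lambda,\qquad\alpha:=\arctan\frac a\kappa,\qquad\alpha_1:=\arctan a,\qquad\ell:=\frac12\log\frac{\lambda+a^2}q.$$
We have $4i\kappa W_\lambda(b)=(b-i\kappa)^{-2}-(b+i\kappa)^{-2}$ and
$$\int_0^\infty\frac{v^{it}}{(v+p)^2}\,dv=p^{it-1}\frac{\pi t}{\sinh\pi t}\quad\text{for }|\arg p|<\pi.$$
We use this with $p=-a\mp i\kappa=(\lambda+a^2)^{1/2}e^{\mp i\phi}$, where $\phi:=\frac\pi2+\alpha$. Multiplying by $q^{-it/2}$ and taking real parts, we get
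$$m_\lambda(a,t)=\frac{\pi t}{2\sinh\pi t}\,\frac{\cos(t\ell)\cosh(t\phi)-\frac a\kappa\sin(t\ell)\sinh(t\phi)}{\lambda+a^2}.$$
Hence
\begin{equation}\label{e:UV}
\begin{split}
m_\lambda(a,t)+m_\lambda(-a,t)&=\frac{\pi t\cosh(\pi t/2)}{\sinh\pi t}\,U_\lambda,\\
m_\lambda(a,t)-m_\lambda(-a,t)&=\frac{\pi t\sinh(\pi t/2)}{\sinh\pi t}\,V_\lambda,
\end{split}
\end{equation}
where $U_\lambda:=u_\lambda/(\lambda+a^2)$, $V_\lambda:=v_\lambda/(\lambda+a^2)$, and
\begin{align*}
u_\lambda&:=\cos(t\ell)\cosh(t\alpha)-\tfrac a\kappa\sin(t\ell)\sinh(t\alpha),\\
v_\lambda&:=\cos(t\ell)\sinh(t\alpha)-\tfrac a\kappa\sin(t\ell)\cosh(t\alpha).
\end{align*}
Note that
\begin{equation}\label{e:der}
\partial_\lambda\ell=\frac1{2(\lambda+a^2)},\qquad\partial_\lambda\alpha=-\frac a{2\kappa(\lambda+a^2)}.
\end{equation}
Since $\ell=0$ for $\lambda=1$, we obtain
\begin{equation}\label{e:mainterms}
\begin{split}
-\partial_\lambda U_\lambda|_{\lambda=1}&=q^{-2}\big(\cosh(t\alpha_1)+at\sinh(t\alpha_1)\big),\\
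-\partial_\lambda V_\lambda|_{\lambda=1}&=q^{-2}\big(\sinh(t\alpha_1)+at\cosh(t\alpha_1)\big).
\end{split}
\end{equation}

{\em Step 2: the definition of $W$.} Consider the partial fraction decomposition
$$H(y):=\frac{1+y\sum_{j=1}^J1/j}{y^2\prod_{j=1}^J(1+y/j)}=\frac1{y^2}-\sum_{j=1}^J\frac{c_j}{y+j}.$$
The numerator is chosen so that there is no term in $1/y$. Since $H(y)=O(y^{-J-1})$ at infinity, $\sum_jc_j=0$. Let $\Lambda$ be a large number. For a function $f$ of $\lambda$, set
$$\overline f:=\Lambda^{-2}\sum_{j=1}^Jc_jf(1+j\Lambda^2),\qquad Df:=-f'(1)-\overline f.$$
Then
\begin{equation}\label{e:h}
h(a):=D\Big(\frac1{\lambda+a^2}\Big)=\Lambda^{-4}H(q/\Lambda^2)>0.
\end{equation}
We define $W:=DW_\lambda=-h'/2$. This function is odd and has the required decay. By (\ref{e:UV}), it remains to show that $DU>0$ and $DV\geq0$ for $a,t\geq0$. We claim that, with constants depending only on $J$,
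\begin{align}
|\overline V|&\lesssim\Lambda^{-1}q^{-2}\,at\cosh(t\alpha_1)&&\text{for }a\geq0,\label{e:c1}\\
|\overline U|&\lesssim\Lambda^{-4}\cosh(t\alpha_1)&&\text{for }0\leq a\leq1,\label{e:c2}\\
\big|\overline U-\overline U|_{t=0}\big|&\lesssim\Lambda^{-1}q^{-2}\,at\sinh(t\alpha_1)&&\text{for }a\geq1.\label{e:c3}
\end{align}
Suppose that these hold and take $\Lambda$ large. Comparing with (\ref{e:mainterms}), we get $DV\geq0$ for all $a\geq0$, and $DU>0$ for $a\leq1$. For $a\geq1$ we get $DU\geq DU|_{t=0}=h(a)>0$. So only the claim remains to be proved.

{\em Step 3: proof of the claim.} Below, $\lambda\in[\Lambda^2,2J\Lambda^2]$, so that $\kappa\approx\Lambda$, $\ell\geq0$, and $0\leq\alpha\leq\min(\alpha_1,a/\kappa)$. If $a\geq1$ then $\alpha_1\geq\pi/4$, so $t\lesssim\sinh(t\alpha_1)$. Therefore
\begin{equation}\label{e:uv}
\begin{split}
|v_\lambda|&\leq\big(\alpha+\tfrac a\kappa\ell\big)\,t\cosh(t\alpha_1)\quad\text{for }a\geq0,\\
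|u_\lambda-1|&\lesssim\big(1+\ell^2+\tfrac a\kappa\ell\big)\,t\sinh(t\alpha_1)\quad\text{for }a\geq1.
\end{split}
\end{equation}

Assume first that $a^2\leq2J\Lambda^2$. Then $\lambda+a^2\approx\Lambda^2$, $a/\kappa\lesssim1$, $q\lesssim\Lambda^2$, and $(1+\ell)^2\lesssim e^{2\ell}\approx\Lambda^2/q$. The bound $|u_\lambda|\lesssim\cosh(t\alpha_1)$ gives (\ref{e:c2}). From (\ref{e:uv}),
$$|\overline V|\lesssim\Lambda^{-5}(1+\max_\lambda\ell)\,at\cosh(t\alpha_1)\lesssim\Lambda^{-3}q^{-1}at\cosh(t\alpha_1),$$
which implies (\ref{e:c1}). For $a\geq1$, the left side of (\ref{e:c3}) is $\lesssim\Lambda^{-2}q^{-1}t\sinh(t\alpha_1)$. This implies (\ref{e:c3}), because $q\lesssim a\Lambda$.

Assume now that $a^2\geq2J\Lambda^2$, so $a\geq\kappa$ and $\lambda+a^2\approx q\approx a^2$. By (\ref{e:der}),
$$\ell\lesssim\frac{\Lambda^2}{a^2},\qquad|\partial_\lambda\ell|\lesssim\frac1{a^2},\qquad|\partial_\lambda\alpha|\lesssim\frac1{a\Lambda},\qquad\Big|\partial_\lambda\frac a\kappa\Big|\lesssim\frac a{\Lambda^3}.$$
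Moreover, $\alpha_1-\alpha=\arctan(\kappa/a)-\arctan(1/a)\gtrsim\Lambda/a$. Considering $t\leq1$ and $t\geq1$ separately, we deduce that
$$t\cosh(t\alpha)\lesssim\frac a\Lambda\sinh(t\alpha_1).$$
We differentiate $u_\lambda$ and $v_\lambda$ term by term and use $|\sin(t\ell)|\leq t\ell$. This gives
\begin{align*}
|\partial_\lambda u_\lambda|&\lesssim\frac{t\sinh(t\alpha)}{a\Lambda}+\frac{t^2\cosh(t\alpha)}{a^2}\lesssim\frac{t\sinh(t\alpha_1)}{a\Lambda},\\
|\partial_\lambda v_\lambda|&\lesssim\frac{t\cosh(t\alpha)}{a\Lambda}+\frac{t^2\cosh(t\alpha)}{a^2}\lesssim\frac{t\cosh(t\alpha_1)}{a\Lambda}.
\end{align*}
By (\ref{e:uv}), we also have $|u_\lambda-1|\lesssim t\sinh(t\alpha_1)$ and $|v_\lambda|\lesssim t\cosh(t\alpha_1)$. Thus
$$\big|\partial_\lambda(U_\lambda-U_\lambda|_{t=0})\big|\lesssim\frac{t\sinh(t\alpha_1)}{a^3\Lambda},\qquad|\partial_\lambda V_\lambda|\lesssim\frac{t\cosh(t\alpha_1)}{a^3\Lambda}.$$
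Since $\sum_jc_j=0$, we have $|\overline f|\lesssim\sup_{[\Lambda^2,2J\Lambda^2]}|f'|$ for any $f$. Hence (\ref{e:c1}) and (\ref{e:c3}) follow.
\end{proof}

\subsection{Permutation of three points}

\begin{proof}[Proof of Proposition \ref{p:main}]
Consider the surface
$$\Sigma:=\{(a,b,c)\in\R^3:\,ab+bc+ca=1,\ a+b+c>0\}.$$
On $\Sigma$, the numbers $u:=a+c$ and $v:=a+b$ are positive and $uv=q$. The pair $(a,v)\in\R\times(0,\infty)$ parametrizes $\Sigma$. The measure
$$d\omega:=\frac{da\,dv}v=\frac{da\,db}{a+b}$$
equals $\delta(ab+bc+ca-1)\,da\,db\,dc$, so it is invariant under permutations of $a,b,c$. Given $x,y,z\in\R^d$, write $Y:=x-y$, $Z:=x-z$, and
$$Q:=a|y-z|^2+b|z-x|^2+c|x-y|^2=u|Y|^2+v|Z|^2-2aY\cdot Z=v\Big|Z-\frac av\,Y\Big|^2+\frac{|Y|^2}v.$$
Define
$$G(a,b,c):=\int_0^\infty r^s\iiint e^{-rQ}\,d\nu(x)\,d\nu(y)\,d\nu(z)\,\frac{dr}r.$$
Permuting $x,y,z$, we see that $G$ is symmetric in $a,b,c$. Since $\nu$ is regular,
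$$g(r):=\sup_{p\in\R^d}r^{s/2}\int e^{-r|p-y|^2}d\nu(y)\leq C_\nu\min(r^{s/2},r^{(s-d)/2}).$$
By the last expression for $Q$, for some $\eta>0$,
\begin{equation}\label{e:Gbound}
0\leq G\leq\|\nu\|\int_0^\infty g(rv)g(r/v)\,\frac{dr}r\leq C_\nu\min(v,1/v)^\eta.
\end{equation}

Let $W$ be the function from Lemma \ref{l:pos}, and set $I:=\int W(a)G\,d\omega$. We exchange $a$ and $b$, write $1=\frac a{a+c}+\frac c{a+c}$, and then exchange $a$ and $c$ in the second term. We obtain
\begin{equation}\label{e:key}
I=\int W(b)G\,d\omega=2\int\frac au\,W(b)G\,d\omega=2\int_\R\frac aq\int_0^\infty W(v-a)G\,dv\,da.
\end{equation}
All these integrals converge absolutely by (\ref{e:Gbound}). For the last two, note that $\int|a|q^{-1}\min(1,|a+b|^{-\eta})\,da\lesssim\log(2+|b|)$.

Next we expand $G$. For $\sigma\in\R$, let $P_j(\sigma)$ be the tensor valued function in $L^2(\nu)$ given by
$$P_j(\sigma)(x):=e^{\sigma(s+j)/2}\int(x-y)^{\otimes j}\exp(-e^\sigma|x-y|^2)\,d\nu(y).$$
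Its norm decays exponentially as $\sigma\to\pm\infty$, and
$$\int_\R P_j(\sigma)e^{it\sigma/2}\,d\sigma=\Gamma\Big(\frac{s+j+it}2\Big)R_{j,t}\nu.$$
Set $G_j(\xi):=\int_\R\langle P_j(\sigma-\xi),P_j(\sigma+\xi)\rangle_{L^2(\nu)}\,d\sigma$. By the theorems of Plancherel and Fubini,
\begin{equation}\label{e:Gj}
G_j(\xi)=\int_\R\gamma_j(t)\cos(t\xi)\,dt,\qquad\int_\R G_j(\xi)\,d\xi=2\pi\gamma_j(0),
\end{equation}
where
$$\gamma_j(t):=\frac1{4\pi}\Big|\Gamma\Big(\frac{s+j+it}2\Big)\Big|^2\|R_{j,t}\nu\|^2_{L^2(\nu)}\geq0.$$
Write $v=\sqrt q\,e^\xi$, $u=\sqrt q\,e^{-\xi}$, and $w:=a/\sqrt q\in(-1,1)$, so that $d\omega=da\,d\xi$. The Taylor series of $e^{2raY\cdot Z}$ gives
\begin{equation}\label{e:series}
G=q^{-s/2}\sum_{j\geq0}\frac{(2w)^j}{j!}\,G_j(\xi).
\end{equation}
For fixed $a$, termwise integration is justified here and below by the inequality
$$u|Y|^2+v|Z|^2-2|a||Y||Z|\geq(1-|w|)(u|Y|^2+v|Z|^2),$$
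together with (\ref{e:Gbound}) for $a=0$.

We first bound $I$ from above, using its definition. As $W$ is odd, the even $j$ in (\ref{e:series}) cancel when we add the contributions of $a$ and $-a$. By Stirling's formula, $2^j\Gamma(\frac{s+j}2)^2/j!\lesssim j^s$ for $j\geq1$. Moreover, $|w|^j\leq e^{-j/(2q)}\lesssim(q/j)^J$ and $\int|W|q^J\,da<\infty$. Thus, by (\ref{e:Gj}),
\begin{equation}\label{e:upper}
I\lesssim\sum_{j\text{ odd}}j^{s-J}\|R_{j,0}\nu\|^2_{L^2(\nu)}.
\end{equation}

On the other hand, (\ref{e:key}), (\ref{e:Gj}), and (\ref{e:series}) give
$$I=2\int_0^\infty a\,q^{-1-s/2}\sum_{j\geq0}\frac{(2w)^j}{j!}\int_\R\gamma_j(t)\big(m(a,t)-(-1)^jm(-a,t)\big)\,dt\,da.$$
By (\ref{e:pos}), every term is nonnegative. We keep only $j=k$, $1\leq a\leq2$, and $|t|\leq t_0$. On this compact set the continuous function $m(a,t)+m(-a,t)$ is strictly positive, and the Gamma function has no zeros. Hence $I\gtrsim\int_{-t_0}^{t_0}\|R_{k,t}\nu\|^2_{L^2(\nu)}\,dt$. Together with (\ref{e:upper}), this proves the proposition.
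\end{proof}

\section{$\NN(\mu)$ is controlled by finitely many homogeneous kernels}\label{s:finite}

We call a family $\FF\subset\KK$ of real homogeneous kernels {\em complete} if its closed complex linear span in $\KK$ contains $P(x/|x|)|x|^{-s}$ for every odd polynomial $P$.

\begin{propo}\label{p:finite}
Every complete family contains a finite sufficient subfamily.
\end{propo}

\begin{proof}
The kernels of a complete family $\FF$ have no common zero, and by compactness of $\Sp$ the same holds for finitely many of them. So it is enough to find a finite subfamily satisfying (\ref{e:suff}). Suppose that there is none. The space of homogeneous kernels in $\KK$ is separable, so there is a dense sequence $\{L_i\}$ in $\FF$. For each $n$ there is a regular measure $\nu_n$ with
$$\NN(\nu_n)=1\quad\text{and}\quad\max_{i\leq n}\|T_{L_i}\|_{\nu_n}\leq1/n.$$

{\em Step 1: homogeneous kernels.} The kernels $L$ with $\|T_L\|_{\nu_n}\to0$ form a closed subspace of $\KK$, because $\NN(\nu_n)=1$. By completeness, $\|R_{j,0}\|_{\nu_n}\to0$ for each odd $j$. In particular, by Lemma \ref{l:growth} applied to the Riesz kernel,
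\begin{equation}\label{e:theta0}
\Theta(\nu_n)\to0.
\end{equation}
The space of symmetric $j$-tensors has dimension at most $(j+1)^d$. In an orthonormal basis, each component of the kernel of $R_{j,0}$ has norm $\lesssim j^2$ in $\KK$. Thus $\|R_{j,0}\|^2_{\nu_n}\lesssim j^{d+4}$. Taking $J:=2d+6$, dominated convergence gives
$$\delta_n:=\sum_{j\text{ odd}}j^{s-J}\|R_{j,0}\|^2_{\nu_n}\to0.$$
For any Borel set $F$, the measure $\nu_n|_F$ is regular. By Proposition \ref{p:main}, for odd $k$,
\begin{equation}\label{e:small}
\int_{-t_0}^{t_0}\int_F|R_{k,t}(\nu_n|_F)|^2\,d\nu_n\,dt\leq C(k,t_0)\,\delta_n\,\nu_n(F).
\end{equation}

{\em Step 2: square functions.} Let $\Psi$ be the space of odd smooth functions supported in the closed unit ball. For $\psi\in\Psi$, let $p_n(\psi)$ be the least constant such that
$$\int_FS_\psi(\nu_n|_F)^2\,d\nu_n\leq p_n(\psi)^2\,\nu_n(F)\quad\text{for all Borel sets }F.$$
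This is a seminorm in $\psi$. By Plancherel's theorem in the variable $\log r$, for regular $\nu$,
\begin{equation}\label{e:mellin}
S_\psi\nu(x)^2=\frac1{2\pi}\int_\R|T_{L^t}\nu(x)|^2\,dt,
\end{equation}
where
$$L^t(x):=\frac{\Omega_t(x/|x|)}{|x|^{s+it}},\qquad\Omega_t(e):=\int_0^1r^{s+it}\psi(re)\,\frac{dr}r.$$
Three integrations by parts give $\|\Omega_t\|_{C^2(\Sp)}\lesssim(1+|t|)^{-3}\|\psi\|_{C^5}$. Hence $\|L^t\|_\KK\lesssim(1+|t|)^{-1}\|\psi\|_{C^5}$, and so
\begin{equation}\label{e:equi}
p_n(\psi)\lesssim\|\psi\|_{C^5}\quad\text{uniformly in }n.
\end{equation}

We claim that $p_n(\psi)\to0$ for each $\psi\in\Psi$. Given $\epsilon>0$, choose $t_0$ so that $\int_{|t|>t_0}\|L^t\|_\KK^2\,dt<\epsilon$. The map $t\mapsto\Omega_t\in C^2(\Sp)$ is continuous. Hence it can be approximated uniformly on $[-t_0,t_0]$ by finite sums $\sum_i\varphi_i(t)P_i$, with $\varphi_i$ continuous and $P_i$ homogeneous polynomials of odd degree. Since $\NN(\nu_n)=1$, we can fix such a sum so that the error contributes at most $\epsilon$ to $p_n(\psi)^2$ in (\ref{e:mellin}), for all $n$. Each $P_i(x/|x|)|x|^{-s-it}$ is a linear combination of components of the kernel of some $R_{k,t}$ with $k$ odd. By (\ref{e:small}), $\limsup_np_n(\psi)^2\lesssim\epsilon$, and the claim follows.

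The set $\{\psi\in\Psi:\|\psi\|_{C^6}\leq1\}$ is totally bounded in $C^5$. So the claim and (\ref{e:equi}) imply that
\begin{equation}\label{e:eta}
\eta_n:=\sup\{p_n(\psi):\,\psi\in\Psi,\ \|\psi\|_{C^6}\leq1\}\to0.
\end{equation}

{\em Step 3: a contradiction with Theorem \ref{t:JNT}.} Let $\mu_n$ be a translate of
$$\big(\eta_n+\Theta(\nu_n)+1/n\big)^{-1}\nu_n.$$
By (\ref{e:theta0}) and (\ref{e:eta}), $\NN(\mu_n)\to\infty$. On the other hand, $\Theta(\mu_n)\leq1$, and for all $\psi\in\Psi$ and all Borel sets $F$,
\begin{equation}\label{e:test}
\int_FS_\psi(\mu_n|_F)^2\,d\mu_n\leq\|\psi\|^2_{C^6}\,\mu_n(F).
\end{equation}
Let $E_n$ be the support of $\mu_n$. We choose the translations successively so that $D_n:=\dist(E_n,\bigcup_{j<n}E_j)$ satisfies $D_n\geq n$ and $D_n^s\geq2^n\sum_{j\leq n}\|\mu_j\|$.

Then $\mu:=\sum_n\mu_n$ is a Radon measure without atoms, and $\NN(\mu)=\infty$. Suppose that a ball of radius $r$ meets at least two of the sets $E_j$, and let $n$ be the largest index. Then its measure is at most $D_n^s\leq(2r)^s$. Thus $\Theta(\mu)<\infty$. For $x\in E_n$ and $\psi\in\Psi$, Minkowski's inequality gives
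$$S_\psi(\mu|_F)(x)\leq S_\psi(\mu_n|_F)(x)+C_\psi\int_{F\setminus E_n}\frac{d\mu(y)}{|x-y|^s}.$$
By the choice of $D_n$, the kernel $|x-y|^{-s}$, restricted to pairs of points in different sets $E_j$, belongs to $L^2(\mu\times\mu)$. Together with (\ref{e:test}), this gives $\int_FS_\psi(\mu|_F)^2\,d\mu\leq C_\psi\mu(F)$ for all $F$.

Take $F=3Q$, and note that $\psi_r*\mu=\psi_r*(\mu|_{3Q})$ on $Q$ for $r\leq\ell(Q)$. By Theorem \ref{t:known}$(a)$, $f\mapsto S_\psi(f\mu)$ is bounded in $L^2(\mu)$ for all $\psi\in\Psi$. By dilation, the same holds for all odd $\psi\in C_c^\infty(\R^d)$. Theorem \ref{t:JNT} now gives $\NN(\mu)<\infty$, which is a contradiction.
\end{proof}

\section{The linear images of one kernel form a complete family}\label{s:span}

Let $\mathcal Y_l$ be the space of spherical harmonics of degree $l$, and write $\zeta:=x_1+ix_2$, so that $\zeta^l\in\mathcal Y_l$. We identify homogeneous kernels with their restrictions to $\Sp$.

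\begin{lema}\label{l:stretch}
If $\tau\neq1$, the components of the kernels $K_e$, $e\in\Sp$, form a complete family.
\end{lema}

\begin{proof}
On $\Sp$ we have $K_e(x)=x\,\varphi(x\cdot e)$, where $\varphi(t):=(1+\eta t^2)^{-p}$, $p:=(s+1)/2$, and $\eta:=\tau^2-1$. Let $\sigma$ be the normalized surface measure. By the Funk-Hecke formula, for $P\in\mathcal Y_{2m}$,
$$\int K_e(x)P(e)\,d\sigma(e)=b_m\,xP(x),\qquad b_m:=\int\varphi(x_1)\zeta^{2m}\,d\sigma.$$
The functions $x_iP(x)$ span all odd polynomials on $\Sp$. So it suffices to show that $b_m\neq0$ for all $m\geq0$.

Integration by parts against a Gaussian shows that $\int x_1^{2j}\zeta^{2m}\,d\sigma$ vanishes for $j<m$, and that
$$\int x_1^{2j}\zeta^{2m}\,d\sigma=\frac{j!\,(1/2)_j}{(j-m)!\,(d/2)_{j+m}}\quad\text{for }j\geq m,$$
where $(\cdot)_j$ is the rising factorial. Summing the binomial series of $\varphi$ for $|\eta|<1$, and using Euler's integral, we get
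\begin{align*}
b_m&=(-\eta)^m\,\frac{(p)_m(1/2)_m}{(d/2)_{2m}}\;{}_2F_1\big(p+m,m+\tfrac12;2m+\tfrac d2;-\eta\big)\\
&=c_m(-\eta)^m\int_0^1\frac{t^{m-1/2}(1-t)^{m+(d-3)/2}}{(1+\eta t)^{p+m}}\,dt,
\end{align*}
with $c_m>0$. By analyticity, this holds for all $\eta>-1$. Hence $b_m\neq0$ when $\eta\neq0$.
\end{proof}

The next lemma is a case of the classical irreducibility of the degenerate principal series of $GL(d,\R)$ (see \cite{HL}). We include a direct proof.

\begin{lema}\label{l:irred}
If $K\in\KK$ is real, homogeneous, and not identically zero, then the family $\{K\circ A:A\in GL^+(d)\}$ is complete.
\end{lema}

\begin{proof}
The closed span $\XX$ of the family is invariant under $GL^+(d)$ and under complex conjugation. The real harmonics of each degree form an irreducible real representation of $SO(d)$. Averaging over rotations, we see that $\mathcal Y_l\subset\XX$ as soon as some element of $\XX$ is not orthogonal to $\mathcal Y_l$. This happens for some odd $l$.

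Suppose that $\mathcal Y_l\subset\XX$ and let $f:=\zeta^l|x|^{-s-l}$. The derivatives of $f$ along linear vector fields belong to $\XX$. Since
$$\zeta\,\partial_{\bar\zeta}f=-\frac{s+l}2\,\zeta^{l+2}|x|^{-s-l-2},$$
we get $\mathcal Y_{l+2}\subset\XX$. If $l\geq3$ then, using $\int|\zeta|^{2j}\,d\sigma=j!/(d/2)_j$,
$$\int(\bar\zeta\,\partial_\zeta f)\,\bar\zeta^{\,l-2}\,d\sigma=\int\Big(l|\zeta|^{2l-2}-\frac{s+l}2|\zeta|^{2l}\Big)d\sigma=\frac{l\,(l+d-2-s)}{2l+d-2}\int|\zeta|^{2l-2}\,d\sigma.$$
This is positive because $s<d$, so $\mathcal Y_{l-2}\subset\XX$. Hence $\XX$ contains $\mathcal Y_l$ for every odd $l$.
\end{proof}

\section{Bounded singular integrals in generic position}\label{s:end}

We treat both theorems together. Let $(K_\omega)_{\omega\in\Omega}$ denote either the family $(K_e)_{e\in\Sp}$ or the family $(K\circ A)_{A\in GL^+(d)}$ with $K$ as in Theorem \ref{t:general}. In both cases $\Omega$ is a connected real analytic manifold. A homogeneous real analytic kernel extends holomorphically to a conical neighborhood of $\R^d\setminus\{0\}$ in $\C^d$. By Cauchy's estimates, it follows that the components of $K_\omega$ are real analytic functions of $\omega$ with values in $\KK$.

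Let $\mathcal U_M\subset\Omega^M$ be the set of $(\omega_1,\ldots,\omega_M)$ such that the components of $K_{\omega_1},\ldots,K_{\omega_M}$ form a sufficient family. This set is open.

\begin{lema}\label{l:thin}
If $G\subset\Omega$ is not thin, then $G^M\cap\mathcal U_M\neq\emptyset$ for some $M$.
\end{lema}

\begin{proof}
Let $\Phi\in\KK^*$ vanish on the components of $K_\omega$ for all $\omega\in G$. The function $\omega\mapsto|\Phi(K_\omega)|^2$ is real analytic and vanishes on $G$, so it vanishes identically. By the Hahn-Banach theorem and Lemmas \ref{l:stretch} and \ref{l:irred}, the components of $K_\omega$, $\omega\in G$, form a complete family. Now apply Proposition \ref{p:finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:riesz}$(a)$, $(b)$ and Theorem \ref{t:general}$(a)$, $(b)$]
In both theorems, part $(a)$ follows from Lemmas \ref{l:thin} and \ref{l:reg}. For $(b)$, let $G$ be the set of $\omega$ such that $\|T_{K_\omega}\|_\mu<\infty$. If $G$ is not thin, the same lemmas give $\NN(\mu)<\infty$. Then $\mu$ satisfies the energy condition by Theorem \ref{t:JNT}.
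\end{proof}

\begin{proof}[Proof of Theorem \ref{t:riesz}$(c)$]
We may assume that $\NN(\mu)=1$. By $(a)$, there exist $i$, $\epsilon>0$, and compactly supported unit vectors $f\in L^2(\mu)$ and $g\in L^2(\mu;\C^d)$ such that the function
$$F(e):=\langle T_{K_e,\epsilon}(f\mu),g\rangle$$
satisfies $|F(e_i)|\gtrsim1$. Let $e'$ be a unit vector orthogonal to $e_i$. The periodic function $\theta\mapsto F(e_i\cos\theta+e'\sin\theta)$ extends holomorphically to a strip around $\R$ and is bounded there. The width of the strip and the bound depend only on $d$, $s$, and $\tau$. By Cartan's estimate (see \cite[Lecture 11]{Lv}), the modulus of this function exceeds $\delta$ outside a subset of $[0,\pi]$ of length $\lesssim\delta^c$. Since $|F(e)|\leq\|T_{K_e}\|_\mu$, we conclude by integrating in $e'$.
\end{proof}

Below we use the following observation. If $\Theta(\mu)<\infty$, then replacing the balls in the truncations by the dilates of a fixed ellipsoid does not affect the boundedness in $L^2(\mu)$. This follows from Schur's test.

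\begin{proof}[Proof of Theorem \ref{t:riesz}$(d)$ and Theorem \ref{t:general}$(c)$]
Let $\mu:=\HH^s_E$. Recall that, for $\mu$-a.e.\ $x$, we have $\sup_r\theta_\mu(x,r)<\infty$ and $\limsup_{r\to0}\theta_\mu(x,r)>0$.

We first check that
\begin{equation}\label{e:infty}
\NN(\mu|_F)=\infty\quad\text{whenever }F\subset E\text{ and }\mu(F)>0.
\end{equation}
Suppose not, and set $\nu:=\HH^s_F$. Then $\nu$ satisfies the three conditions of Theorem \ref{t:JNT}. If $s\notin\N$, the energy condition implies that $\theta_\nu(x,r)\to0$ as $r\to0$ for $\nu$-a.e.\ $x$, which is impossible. Let $s\in\N$. For each odd $\psi\in C_c^\infty(\R^d)$ we have $S_\psi\nu<\infty$ $\nu$-a.e. Since $\Theta(\nu)<\infty$, the function $\psi_r*\nu(x)$ is Lipschitz in $\log r$. Hence $\lim_{r\to0}\psi_r*\nu=0$ $\nu$-a.e. By uniform approximation, the same holds for odd Lipschitz functions $\psi$ with compact support. By Theorem \ref{t:known}$(d)$, $F$ is rectifiable. This contradiction proves (\ref{e:infty}).

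Next we show that the Borel set
$$\BB:=\{(x,\omega)\in E\times\Omega:\,T_{K_\omega,*}\mu(x)<\infty\}$$
is null for the product of $\mu$ and the invariant measure on $\Omega$. Suppose that the section $\BB_x\subset\Omega$ has positive measure. Let $G_x$ be the set of points all of whose neighborhoods meet $\BB_x$ in positive measure. Then $G_x$ has positive measure, so by Lemma \ref{l:thin} we have $G_x^M\cap\mathcal U_M\neq\emptyset$ for some $M$. As $\mathcal U_M$ is open, the set $\BB_x^M\cap\mathcal U_M$ has positive measure in $\Omega^M$.

If $\BB$ were not null, this would hold with a fixed $M$ for a set of points $x$ of positive $\mu$ measure. By Fubini's theorem, there would exist $(\omega_1,\ldots,\omega_M)\in\mathcal U_M$ and $F_0\subset E$ with $\mu(F_0)>0$ such that $T_{K_{\omega_i},*}\mu<\infty$ on $F_0$ for all $i$. Applying Theorem \ref{t:known}$(b)$ successively to each component of each $K_{\omega_i}$, we would find $F\subset F_0$ with $\mu(F)>0$ and $\|T_{K_{\omega_i}}\|_{\mu|_F}<\infty$ for all $i$. By Lemma \ref{l:reg}, this contradicts (\ref{e:infty}). Thus, for almost every $\omega$,
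\begin{equation}\label{e:ae}
T_{K_\omega,*}\mu=\infty\quad\mu\text{-a.e.}
\end{equation}

Finally, fix such an $\omega$, and let $A$ be the corresponding linear map. In the case $\Omega=\Sp$, let $K$ denote the Riesz kernel. Suppose that $T_{K,*}\HH^s_{AE}$ is finite on a subset of $AE$ of positive measure. By Theorem \ref{t:known}$(b)$, there is $F\subset E$ with $\mu(F)>0$ and $\Theta(\mu|_F)<\infty$ such that $T_K$ is bounded in $L^2(\HH^s_{AF})$. The image of $\mu|_F$ by $A$ has a bounded density with respect to $\HH^s_{AF}$. Hence $T_{K_\omega}$ is bounded in $L^2(\mu|_F)$. By Theorem \ref{t:known}$(c)$, $T_{K_\omega,*}\mu<\infty$ almost everywhere on $F$, contrary to (\ref{e:ae}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:inv}]
Let $\mu$ have no atoms and let $R$ be bounded in $L^2(\mu)$. Then $\Theta(\mu)<\infty$ by Lemma \ref{l:growth}. If (I) holds, then $\NN(\mu)<\infty$ by Theorem \ref{t:JNT}, and so $R$ is bounded on every invertible linear image of $\mu$. Conversely, suppose that the class is closed under $A$. It is also closed under rotations, and hence under all the maps $A_e$ with $\tau=2$. Then every $T_{K_e}$ is bounded in $L^2(\mu)$, and Theorem \ref{t:riesz}$(b)$ gives the energy condition.
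\end{proof}

\begin{proof}[Proof of Corollary \ref{c:var}]
By Theorem \ref{t:general}$(a)$, $\NN(\mu)<\infty$. By the theorem of David and Semmes \cite{DS}, $s\in\N$ and $\mu$ is uniformly rectifiable. The estimates for the variation then follow from \cite{MT3}.
\end{proof}

\end{document}
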